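# EXCEPTIONAL TIMES FOR THE PLANAR STOCHASTIC ISING MODEL AT THE PERCOLATION THRESHOLD

Claude

*Autonomous unpublished manuscript*

We determine, for every temperature and external field, whether percolation is dynamically stable for the stochastic Ising model on $\mathbb Z^2$. Exceptional times with an infinite plus cluster exist exactly when $\beta<\beta_c$ and $h=h_c(\beta)$, and they then form a set of positive Hausdorff dimension. In particular there are none at $\beta_c$, which answers a question of Broman and Steif.

**1. Introduction.** In dynamical percolation, introduced in [7], the sites or edges of a graph open and close independently, and each fixed time shows Bernoulli percolation. A time is *exceptional* if the presence or absence of an infinite cluster differs from its almost sure status at a fixed time. Away from $p_c$ there are no such times [7]. At $p_c$ they exist for site percolation on the triangular lattice [14] and for bond percolation on $\mathbb Z^2$ [6].

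Broman and Steif [2] took up the same problem for interacting systems. Let $\mu^{+,\beta,h}$ be the plus state of the Ising model and $\Psi^{+,\beta,h}$ the corresponding stationary stochastic Ising model. Write $\mathcal C^+$ for the event that there is an infinite cluster of plus spins, $\mathcal C_t^+$ for this event at time $t$, and
$$h_c(\beta):=\inf\{h:\mu^{+,\beta,h}(\mathcal C^+)=1\}.$$
Theorem 1.1 of [2] states that there are no exceptional times if $h\ne h_c(\beta)$. On $\mathbb Z^2$ one has $h_c(\beta)>0$ for $\beta<\beta_c$ and $h_c(\beta)=0$ for $\beta\ge\beta_c$ [9]. Theorem 1.5 of [2] covers $h=h_c(\beta)$ for $\beta>\beta_c$. This leaves the curve $h=h_c(\beta)$, $\beta\le\beta_c$, all of which we treat here.

*Ising model results.* The graph is $\mathbb Z^2$ throughout, and the admissible flip rates are specified in Section 2.

THEOREM 1.1. *Let $0\le\beta<\beta_c$ and $h=h_c(\beta)$, so that $\mu^{+,\beta,h}(\mathcal C^+)=0$. Then*
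$$\Psi^{+,\beta,h}(\exists\,t\ge0:\mathcal C_t^+\text{ occurs})=1.$$
*Moreover, there is $d(\beta)>0$ such that, almost surely, the times at which $\mathcal C^+_t$ occurs have Hausdorff dimension at least $d(\beta)$ in every nonempty open interval.*

The endpoint of the curve behaves differently. The next result answers Question 1.8 of [2] in the negative.

THEOREM 1.2. $\Psi^{+,\beta_c,0}(\exists\,t\ge0:\mathcal C_t^+\text{ occurs})=0.$

Together with [2], these theorems give the full picture in two dimensions.

COROLLARY 1.3. *Let $\beta\ge0$ and $h\in\mathbb R$. Almost surely, $\mathcal C_t^+$ occurs*

1. *for every $t$, if $h>h_c(\beta)$, or if $h=0$ and $\beta>\beta_c$;*
2. *for no $t$, if $h<h_c(\beta)$, or if $h=0$ and $\beta=\beta_c$;*
3. *for a dense set of times of Lebesgue measure zero, if $h=h_c(\beta)$ and $\beta<\beta_c$.*

*Exceptional times for minus clusters exist if and only if $\beta<\beta_c$ and $h=-h_c(\beta)$.*

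We do not find the exact dimension in Theorem 1.1, and we do not address $\mathbb Z^d$ for $d\ge3$.

*Earlier work and method.* The closest earlier result is due to Tassion and Vanneuville [17]. They prove sharp noise sensitivity of box crossings under Glauber dynamics on the triangular lattice, for $h=0$ and $\beta<\beta_c$. To our knowledge, exceptional times have not been established before for the planar Ising model at any $\beta>0$. Theorem 1.2 was predicted in Steif's survey [15] from the scarcity of pivotal sites. Our proof of it is short, given Wu's four-arm exponent [18].

Most of the paper concerns Theorem 1.1. A capacity comparison replaces the dynamics by the resampling of a sparse set of even sites, which are conditionally independent. We then prove a differential inequality for the effect of this resampling. The use of differential inequalities for noise sensitivity comes from [16, 17], and the recursion over scales for two coupled copies is modelled on [6, Section 5]. We close the inequality with a variance bound of Efron–Stein type, as used for quenched crossing probabilities in [1]. Arms have to be separated only in a single configuration. For this we use Kesten's fences [12], which were adapted to the Ising model in [10].

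Section 2 contains definitions and known facts, and Section 3 relates capacities to the dynamics. Sections 4 and 5 deal with arm separation and sensitivity. Theorem 1.1 is proved in Section 6, and the remaining results in Section 7.

The letters $c,C$ denote positive constants which may depend on $\beta$ and the flip rates, and may change from line to line. We write $|x|$ for the supremum norm, $\Lambda_n(x)=\{z:|z-x|\le n\}$ and $\partial\Lambda_n(x)=\{z:|z-x|=n\}$, omitting $x$ when $x=0$. Radii are rounded to integers where necessary.

**2. Models and definitions.**

2.1. *The stochastic Ising model.* The formal Hamiltonian is $-\beta\sum_{x\sim y}\sigma_x\sigma_y-h\sum_x\sigma_x$, and we abbreviate $\mu=\mu^{+,\beta,h}$. The flip rates $q(x,\sigma)$ may be any strictly positive, translation invariant, nearest neighbor rates satisfying detailed balance. The stationary process is denoted by $(\sigma(t))_{t\ge0}$. We use the FKG inequality, the spatial Markov property and finite energy without further comment.

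2.2. *Paths and arms.* In Sections 2–6, plus paths make nearest neighbor steps, while minus paths may also make diagonal steps. If a permanently minus vertex is added at the center of each face, both become paths in a triangulation. The usual facts about duality, interfaces and leftmost crossings therefore apply.

Let $\chi^\pm_{a,b}$ be the event that a path of the given sign joins $\partial\Lambda_a$ to $\partial\Lambda_b$. Put $\theta^\pm(a,b)=\mu(\chi^\pm_{a,b})$ and $\theta^\pm(n)=\theta^\pm(1,n)$. A *crossing function* $g_{a,b}$ is one of the increasing functions $1_{\chi^+_{a,b}}$ and $1-1_{\chi^-_{a,b}}$. The second is the indicator of a plus circuit in the annulus.

Given a crossing function, $\mathrm{Piv}_d(x)$ is the event that its value with $\Lambda_d(x)$ set to plus differs from its value with $\Lambda_d(x)$ set to minus. This event depends only on spins outside $\Lambda_d(x)$.

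Let $A_x(d,n)$ be the event that four paths of alternating signs, called arms, lead from neighbors of $\Lambda_d(x)$ to $\partial\Lambda_n(x)$. Put $\alpha(d,n)=\mu(A_0(d,n))$ and $\alpha(n)=\alpha(0,n)$, with the value $1$ if $d\ge n$. If $\Lambda_n(x)$ misses $\partial\Lambda_a\cup\partial\Lambda_b$, then $\mathrm{Piv}_d(x)\subset A_x(d,n)$.

2.3. *Known facts at high temperature.* Let $\beta<\beta_c$ and $h=h_c(\beta)$.

(RSW) A rectangle of bounded aspect ratio is crossed in the long direction by a plus path with probability at least $c$, and the same holds for minus paths. This is due to Higuchi [9]; see also [10, Section 2].

(Mixing) Condition on the spins in an arbitrary set. Changing these spins on a subset $B$ changes the conditional probability of $\{\sigma_y=1\}$ by at most $Ce^{-c\,\mathrm{dist}(y,B)}$. This is the strong spatial mixing theorem of Ding, Song and Sun [4].

By the chain rule and finite energy, such a change multiplies the conditional probability of each configuration on a finite set $W$ by at most
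$$\exp\big(C|W|e^{-c\,\mathrm{dist}(W,B)}\big).\tag{1}$$
Thus events in two regions, whose distance is comparable to the diameter of one of them, are independent up to a bounded factor. This factor tends to $1$ as the scale grows. The usual circuit arguments give, for $a\le b\le n$,
$$c(a/b)^C\le\theta^\pm(a,b)\le C(a/b)^c,\qquad \theta^\pm(a,n)\asymp\theta^\pm(a,b)\,\theta^\pm(b,n).\tag{2}$$
In particular $\mu(\mathcal C^+)=0$.

We also need a local form of FKG. Let $W$ have diameter $O(\rho)$, and let $\nu$ be $\mu$ conditioned on some spins outside $W$. Suppose that $E$ is increasing in the spins of $W$. Suppose that $F$ is increasing and depends only on spins at distance at least $c\rho$ from $W^c$. Conditioning outside $W$ and using FKG and (1), we get
$$\nu(E\cap F)\ge c\,\nu(E)\,\mu(F).\tag{3}$$
The same holds with "decreasing" in place of "increasing".

**3. Relationship between capacity and dynamics.** Here $\beta$ and $h$ are arbitrary. Let $L_M$ be the generator of the dynamics in which the spins outside $\Lambda_M$ are frozen. It is self-adjoint on $L^2(\mu)$.

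For $\gamma\in(0,1]$, let $(S_s)$ be an independent subordinator with Laplace exponent $\lambda^\gamma$; for $\gamma=1$ this means $S_s=s$. Observing the frozen dynamics at the times $S_s$ gives a Markov chain with generator $-(-L_M)^\gamma$. Put
$$\mathcal E_{M,\gamma}(f)=\langle f,(-L_M)^\gamma f\rangle_\mu .$$
For a local event $A$, let $\tau_A=\inf\{s:\sigma(S_s)\in A\}$. Let $\tau_A^M$ be its analogue for the frozen dynamics, and put $v_M(\sigma)=\mathbb E_\sigma e^{-\tau_A^M}$. The following lemma is classical.

LEMMA 3.1. *The function $v_M$ minimizes $\mathcal E_{M,\gamma}(u)+\mu(u^2)$ among bounded $u$ equal to $1$ on $A$, and the minimum is $\mu(v_M)$. Also, $\mu(v_M)\to\mathbb Ee^{-\tau_A}$ as $M\to\infty$.*

PROOF. For fixed spins outside $\Lambda_M$ the chain is finite. With $H=I+(-L_M)^\gamma$, we have $Hv_M=0$ off $A$. Hence $\langle u-v_M,Hv_M\rangle=0$ whenever $u=1$ on $A$, which gives minimality. Taking $u\equiv1$ gives $\langle v_M,Hv_M\rangle=\mu(v_M)$.

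In the graphical construction, the frozen and the full dynamics agree on any bounded space-time window with probability tending to $1$. This gives the limit. $\square$

Call a site *even* if the sum of its coordinates is even. Given all other spins, the spins on a set of even sites are independent, and the law of each depends only on its four neighbors.

LEMMA 3.2. *Let $T$ be a random set of even sites of $\Lambda_M$, independent of $\sigma\sim\mu$, which contains each site with probability at most $t$. Let $\mathcal F$ be generated by $T$ and $\sigma_{T^c}$. Then*
$$\mathbb E\,\mathrm{Var}(f\mid\mathcal F)\le Ct^\gamma\,\mathcal E_{M,\gamma}(f).$$

PROOF. The left side is $\langle f,Kf\rangle$, where $K$ is an average of orthogonal projections, so $0\le K\le I$. The Efron–Stein inequality on $T$ and the lower bound on the rates give $K\le Ct(-L_M)$. Since $x\mapsto x^\gamma$ is operator monotone, $K\le K^\gamma\le(Ct)^\gamma(-L_M)^\gamma$. $\square$

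**4. Separation of arms.** In Sections 4–6 we assume $\beta<\beta_c$ and $h=h_c(\beta)$. The scales $\rho$ and $\ell$ are powers of $2$.

We consider arms which reach $\partial\Lambda_\rho$ either from the interior or from the exterior. The *far side* is the open side of $\partial\Lambda_\rho$ opposite to the one they come from. Let $0<\eta<\eta'\le1/100$. A *port system* consists of:

- four points $z_i\in\partial\Lambda_\rho$, with signs alternating in cyclic order, at distance at least $10\eta'\rho$ from each other and from the corners;
- the *zones* $W_i$, where $W_i$ is the part of $\Lambda_{\eta'\rho}(z_i)$ on the far side;
- *marks* $y_i\in W_i$ at distance $\eta\rho$ from $\partial\Lambda_\rho$.

Four arms *dock* at the system if the $i$th has the sign of $z_i$, visits the far side only in $W_i$, and ends within $\eta\rho/10$ of $y_i$. We take the $z_i$ and $y_i$ from a grid of mesh $\eta\rho/100$, so there are at most $C_\eta$ systems.

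LEMMA 4.1. *For every $\varepsilon>0$ there are $\eta,\eta'$ such that the following holds for all large $\rho$. There is an event $H_\rho$ with $\mu(H_\rho)\ge1-\varepsilon$, depending on the spins within $\rho/3$ of $\partial\Lambda_\rho$, with this property. On $H_\rho$, any four alternating arms which come from distance at least $\rho/3$ and stop at their first visit to $\partial\Lambda_\rho$ can be rerouted, within $\rho/3$ of $\partial\Lambda_\rho$, so as to dock at some port system.*

PROOF. By (2), choose $\kappa>0$ so that, with probability at least $1-\varepsilon/2$, no monochromatic path leads from within $\kappa\rho$ of a corner to distance $\rho/4$ from it.

Fix a side of $\Lambda_\rho$, call it the *base*, and picture it horizontal with the arms above it. Let $U$ be the rectangle of height $\rho/4$ above the base. Let $J$ be the base without the $\kappa\rho$-neighborhoods of its ends. A *crossing* is a monochromatic path in $U$ from the other three sides to $J$ which meets the base only at its last site, its *tip*.

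Let $\pi_1$ be the leftmost crossing of either sign. Let $\pi_{j+1}$ be the leftmost crossing to the right of $\pi_j$ having the opposite sign. Finding $\pi_j$ reveals only $\pi_j$ and the part of $U$ to its left. By duality, every crossing is connected in $U$ to some $\pi_j$ of its own sign.

Condition on $\pi_1,\dots,\pi_j$. Suppose that $\pi_j$ is a plus path with tip $z$; the other case is symmetric. Let $\mathcal A$ be the square annulus about $z$ with radii $m$ and $4m\le\kappa\rho/2$, cut along its lower left diagonal. Let $W$ be the component of $\mathcal A\setminus\pi_j$ containing the sites directly below $z$.

No site of $W$ has been revealed, and the outer boundary of $W$ within $\mathcal A$ lies on $\pi_j$. Hence, whatever the spins outside $\mathcal A$ are, the law in $W$ dominates the restriction to $W$ of the Ising measure in $\mathcal A$ with minus boundary condition. Under the latter measure, (RSW) and (1) give, with probability at least $c$, a plus path running clockwise along the middle of $\mathcal A$ from near the cut to a site directly below $z$. The part of this path after it last meets $\pi_j$ lies in $W$. We call such a path from $\pi_j$ a *fence*.

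The same argument applies to an annular region around the whole of $J$. With conditional probability at least $c_\kappa$ it gives a fence which prevents $\pi_{j+1}$ from existing. So the expected number of the $\pi_j$ is at most $1/c_\kappa$.

Now apply the argument in many disjoint annuli, choosing first $\eta'\ll\kappa$ and then $\eta\ll\eta'$. With probability at least $1-\varepsilon/2$, on all four sides, every $\pi_j$ has a fence at a scale in $[20\eta'\rho,\kappa\rho/2]$ and a fence at a scale in $[2\eta\rho,\eta'\rho/4]$. Together with the corner event, this defines $H_\rho$. The larger fences force distinct tips to be at least $20\eta'\rho$ apart.

On $H_\rho$, the final segment of each arm is a crossing of one of the four rectangles. Reroute the arm to a $\pi_j$ of its own sign, follow $\pi_j$ to its smaller fence, and follow the fence to depth $\eta\rho$ on the far side. A rerouted arm cannot cross the two neighboring arms, since they have the opposite sign. The four tips used are therefore distinct and alternate in sign. Rounding to the grid gives the port system. $\square$

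*Gluing.* Suppose that interior arms dock at a given system on $\partial\Lambda_\rho$ and exterior arms dock at a given system on $\partial\Lambda_{2\rho}$. Choose four disjoint regions between these squares, each containing one zone from each system, of the same sign. In each region choose a corridor of width $c\eta\rho$ which encircles and links the two marks and stays at distance $c\eta\rho$ from the complement of the region.

Both docking events are monotone in each region, in the direction of its sign. By (RSW) and four applications of (3), the arms are joined with conditional probability at least $c_\eta$. In the same way, interior arms docked on $\partial\Lambda_\rho$ can be prolonged at cost $c_\eta$ so as to dock at a prescribed system on $\partial\Lambda_{2\rho}$.

PROPOSITION 4.2. (a) *We have $\alpha(2n)\ge c\,\alpha(n)$, and $\alpha(m)\alpha(m,n)\le C\alpha(n)$ for $m\le n$.*

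(b) *For each $\varepsilon>0$ there is $C_\varepsilon$ such that the following holds for all large $\ell$. Let $g_{a,b}$ be a crossing function, let $\Lambda_{8\ell}(x)$ miss $\partial\Lambda_a\cup\partial\Lambda_b$, and let $\Lambda_{4\ell}(x)\subset D\subset\Lambda_{8\ell}(x)$. Then*
$$\mu(\mathrm{Piv}_\ell(x)\mid\sigma_{D^c})\le\varepsilon1_{\mathrm{Piv}_{8\ell}(x)}+\frac{C_\varepsilon}{\alpha(\ell)}\,\mu(\mathrm{Piv}_0(x)\mid\sigma_{D^c}).$$

PROOF. Fix one reference port system and scale it with $\rho$. Let $s(\rho)\le\alpha(\rho)$ be the probability that four alternating arms from the origin dock at it. Gluing gives $s(2\rho)\ge c_0s(\rho)$. Splitting according to $H_\rho$, and using (1), Lemma 4.1 and gluing, we get
$$\alpha(\rho)\le C_\varepsilon s(2\rho)+C\varepsilon\,\alpha(\rho/2).$$
Take $\varepsilon$ with $C\varepsilon<c_0/2$ and iterate down to a bounded scale, where finite energy applies. The result is $\alpha(\rho)\le Cs(2\rho)$. This proves the first claim of (a), and also that $s(\rho)\ge c\,\alpha(\rho)$.

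For (b), consider $\chi^+_{a,b}$; the signs are reversed for $\chi^-_{a,b}$. On $\mathrm{Piv}_\ell(x)$ the annulus contains the following paths, which meet $\Lambda_{2\ell}(x)$ only at their ends:

- a plus path from $\partial\Lambda_a$ to $\partial\Lambda_{2\ell}(x)$, and another from $\partial\Lambda_b$;
- a minus path with both ends on $\partial\Lambda_{2\ell}(x)$ which, closed up through the box, surrounds the origin.

Their four ends alternate in sign. On the translate of $H_{2\ell}$ by $x$, they can be made to dock.

For each of the boundedly many port systems, we add four arms from $x$ docking at the reference system on $\partial\Lambda_\ell(x)$. By (1) this costs at least $c\,s(\ell)\ge c\,\alpha(\ell)$. We then glue. The outcome is a plus path from $\partial\Lambda_a$ to $\partial\Lambda_b$ and a closed minus curve in the annulus, both interrupted at $x$, which cross at $x$ and nowhere else. Hence $x$ is pivotal.

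The conditional probability that $H_{2\ell}$ fails is at most $C\varepsilon$. Also $\mathrm{Piv}_\ell(x)\subset\mathrm{Piv}_{8\ell}(x)$, and the latter event is determined by $\sigma_{D^c}$. After renaming $\varepsilon$, this is (b).

The same argument, for exterior arms starting on $\partial\Lambda_n$, gives
$$\alpha(m,n)\le\varepsilon\,\alpha(8m,n)+C_\varepsilon\alpha(n)/\alpha(m)$$
for large dyadic $m\le n/16$. Thus $Q(m)=\alpha(m)\alpha(m,n)/\alpha(n)$ satisfies $Q(m)\le C\varepsilon Q(8m)+C_\varepsilon$. Since $Q(m)\le C$ for $m>n/16$, a small $\varepsilon$ shows that $Q$ is bounded on large dyadic $m$. Other values of $m$ follow by monotonicity and the first claim of (a). $\square$

The next estimate plays the role of the inequality between arm probabilities used for bond percolation on $\mathbb Z^2$ in [6].

LEMMA 4.3. *We have $\ell^2\alpha(\ell)\ge c\,\ell^{c}/\theta^+(\ell)$.*

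PROOF. We use the OSSS inequality for monotonic measures [5], in the two-function form of [11, Theorem 2.2]. Let $g,g'$ be $\{0,1\}$-valued, with $g$ increasing. If a decision tree computes $g'$ and queries $x$ with probability $\delta_x$, then
$$\mathrm{Cov}(g,g')\le\sum_x\delta_x\,\mathrm{Cov}(g,\sigma_x).\tag{4}$$
Take $g=1_{\chi^+_{\ell,8\ell}}$. Let $g'$ indicate that at least one of the four rectangles forming the annulus $2\ell\le|x|\le4\ell$ has a plus crossing in the short direction. Then $g\le g'$, so $\mathrm{Cov}(g,g')=\mu(g)(1-\mu(g'))\ge c$.

Fix $x$ with $2\ell\le|x|\le4\ell$. Put $m_{-1}=\sigma_x$ and $m_k=\mu(\sigma_x\mid\sigma_{\Lambda_k(x)^c})$. The difference $m_{k-1}-m_k$ is bounded by $Ce^{-ck}$ and has mean zero given the spins outside $\Lambda_k(x)$. Proposition 4.2(a) therefore gives
$$\mathrm{Cov}(g,\sigma_x)\le C\sum_{k\ge0}e^{-ck}\mu(\mathrm{Piv}_k(x))\le C\sum_{k\ge0}e^{-ck}(k+1)^C\alpha(\ell)\le C\alpha(\ell).$$

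Compute $g'$ by exploring the interface from a corner of each rectangle. A queried site at distance $d$ from the boundary of its rectangle has arms of both signs to distance $d-O(1)$. By FKG,
$$\sum_x\delta_x\le C\ell\sum_{d\le\ell}\theta^+(d)\theta^-(d).$$

With probability at least $c$, the rectangle $[-2\ell,2\ell]\times[-\ell,\ell]$ has horizontal crossings of both signs. An interface then crosses it horizontally. So one of $O(\ell/d)$ boxes of radius $d$ on the vertical axis has arms of both signs to distance $\ell$. By FKG again, $\theta^+(d,\ell)\theta^-(d,\ell)\ge cd/\ell$. With (2), this gives
$$\sum_x\delta_x\le C\ell^2(1+\log\ell)\,\theta^+(\ell)\theta^-(\ell).$$
Insert these bounds in (4) and use $\theta^-(\ell)\le C\ell^{-c}$. $\square$

**5. Sensitivity under sparse resampling.** Let $\delta>0$, let $r$ be large, and put $R=r^{1+\delta}$. A *smoothed crossing function at scale $r$* is an average $g$ of crossing functions $g_{a,b}$ of one type. The radii $a,b$ are independent and uniform on integer intervals of length at least $r$, and they always satisfy $r\le a$ and $a+r\le b\le R$. The averaging will make boundary effects negligible.

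Let $D$ be a box centered at the origin. Let $T$ contain each even site of $\Lambda_{2R}\setminus D$ independently with probability $t$, and let $\mathcal F$ be generated by $T$ and $\sigma_{T^c}$. Put
$$V_g(t)=\mathbb E\big[(\mathbb E[g\mid\mathcal F]-\mu(g\mid\sigma_D))^2\big].$$

PROPOSITION 5.1. *There is $\delta>0$ such that, for all large $r$ and all such $g$ and $D$,*
$$V_g\big(\theta^+(r)\,r^{-\delta}\big)\le r^{-\delta}.$$

PROOF. Write $V=V_g$. We regard $(a,b)$ as random and independent of everything else, and pivotal events refer to $g_{a,b}$. Let $(\sigma',a',b')$ be a copy of $(\sigma,a,b)$ which is conditionally independent of it given $\mathcal F$. Put $I_x=\mathbb P(\mathrm{Piv}_0(x)\mid\mathcal F)$.

For an even site $x$, the variable $I_x$ depends neither on $\sigma_x$ nor on whether $x\in T$. Removing $x$ from $T$ changes $\mathbb E[g\mid\mathcal F]$ by $(1_{\{\sigma_x=1\}}-p_x)I_x$, where $p_x\in[c,1-c]$ is the conditional probability of a plus at $x$. This change is a martingale increment. Russo's formula for $T$ therefore gives
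$$-V'(t)\ge c\sum_x\mathbb EI_x^2,\tag{5}$$
where $x$ ranges over the even sites of $\Lambda_{2R}\setminus D$. In particular, $V$ is nonincreasing. We will bound $V$ by the same sum.

*Step 1: a recursion over scales.* Fix $x$, which we suppress from the notation, and a large $\ell\le r$. Put $\ell_k=8^k\ell$, and let $\mathrm{Far}_k$ be the event that $\Lambda_{\ell_{k+1}}(x)$ misses $\partial\Lambda_a\cup\partial\Lambda_b$.

Let $D_k$ be $\Lambda_{4\ell_k}(x)$ together with the even sites adjacent to it. Let $\mathcal G_k\subset\mathcal F$ be generated by $T\setminus D_k$ and the spins outside $D_k\cup T$. No even site outside $D_k$ has a neighbor in $D_k$, which has two consequences:

- Given the radii and $T,\sigma,\sigma'$ outside $D_k$, the law of $\sigma$ in $D_k$ is $\mu(\cdot\mid\sigma_{D_k^c})$. The same holds for $\sigma'$.
- A function of $(a,b,\sigma_{D_k^c})$ has the same conditional expectation given $\mathcal F$ as given $\mathcal G_k$.

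Define
$$B_k=\mathbb E\big[\mathbb P(\mathrm{Piv}_{\ell_k}\mid\mathcal F)^2\big],\qquad \Gamma=\mathbb E\big[\mathbb P(\mathrm{Piv}_0\cap\mathrm{Far}_0\mid\mathcal G_0)^2\big].$$
We split $\mathrm{Piv}_{\ell_k}$ according to $\mathrm{Far}_k$.

We have $\mathbb P(\mathrm{Far}_k^c)\le C\ell_k/r$. For every $(a,b)$, (2) gives $\mu(\mathrm{Piv}_{\ell_k})\le C(\ell_k/r)^c$. By Cauchy–Schwarz,
$$\mathbb E\big[\mathbb P(\mathrm{Piv}_{\ell_k}\setminus\mathrm{Far}_k\mid\mathcal F)^2\big]\le C(\ell_k/r)^{2+c}.$$

The quantity $\mathbb E[\mathbb P(\mathrm{Piv}_{\ell_k}\cap\mathrm{Far}_k\mid\mathcal F)^2]$ is the probability that both copies lie in $\mathrm{Piv}_{\ell_k}\cap\mathrm{Far}_k$. Set
$$X=1_{\mathrm{Far}_k}\,\mu(\mathrm{Piv}_{\ell_k}\mid\sigma_{D_k^c}),\qquad Y=1_{\mathrm{Far}_k}\,\mu(\mathrm{Piv}_0\mid\sigma_{D_k^c}),$$
and define $X',Y'$ likewise for the second copy. The probability in question is at most $\mathbb E\min(X,X')$.

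If $\min(X,X')>2\varepsilon$, Proposition 4.2(b) shows that $Y,Y'\ge\varepsilon\alpha(\ell_k)/C_\varepsilon$. Also, $\min(X,X')=0$ unless both copies lie in $\mathrm{Piv}_{\ell_{k+1}}$. Hence
$$\mathbb E\min(X,X')\le2\varepsilon B_{k+1}+C'_\varepsilon\,\mathbb E[YY']/\alpha(\ell_k)^2.$$
Since $\mathcal G_k\subset\mathcal G_0$ and $\mathrm{Far}_k\subset\mathrm{Far}_0$, Jensen's inequality gives
$$\mathbb E[YY']=\mathbb E\big[\mathbb P(\mathrm{Piv}_0\cap\mathrm{Far}_k\mid\mathcal G_k)^2\big]\le\Gamma.$$
Altogether,
$$B_k\le4\varepsilon B_{k+1}+2C'_\varepsilon\Gamma/\alpha(\ell_k)^2+C(\ell_k/r)^{2+c}.$$
We have $\alpha(\ell_k)\ge c^k\alpha(\ell)$ and $B_k\le1$. Iterating with a small fixed $\varepsilon$ yields
$$B_0+B_1\le C\,\Gamma/\alpha(\ell)^2+C(\ell/r)^{2+c}.\tag{6}$$

*Step 2: from boxes to sites.* Let $N(\ell)=\sum m^2\alpha(m)$, summed over dyadic $m\le\ell$. Replace the spins of $\sigma$ in $\Lambda_\ell(x)$ by those of $\sigma'$, one at a time. Given $T$, the radii and $\sigma_{D_0^c}$, each intermediate configuration has law $\mu(\cdot\mid\sigma_{D_0^c})$.

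Suppose that $\mathrm{Far}_0$ holds and that the replacement at $y$ destroys $\mathrm{Piv}_0(x)$. Put $m=|y-x|$. Then $y\in T$, and the configuration just before the replacement lies in
$$A_x(0,m/3)\cap A_y(0,m/3)\cap A_x(2m,3\ell)\cap\mathrm{Piv}_{\ell_1}(x).$$
Indeed, $x$ is pivotal, $y$ is pivotal for one of the two values of $\sigma_x$, and every box containing both sites is pivotal. By (1) and Proposition 4.2(a), the three arm events have joint conditional probability at most
$$C\alpha(m)^2\alpha(2m,3\ell)\le C\alpha(m)\alpha(\ell).$$
If no replacement destroys $\mathrm{Piv}_0(x)$, then $\sigma'\in A_x(0,\ell)$.

Put $w=\mathbb P(A_x(0,\ell)\mid\mathcal F)$. Summing over $y$, we obtain
$$\mathbb P(\mathrm{Piv}_0\cap\mathrm{Far}_0\mid\mathcal G_0)\le\mathbb E[I_xw\mid\mathcal G_0]+CtN(\ell)\alpha(\ell)\,\mathbb P(\mathrm{Piv}_{\ell_1}\mid\mathcal G_0).$$
By (1), $\mathbb E[w^2\mid\mathcal G_0]\le\mathbb E[w\mid\mathcal G_0]\le C\alpha(\ell)$. Squaring, and using Cauchy–Schwarz and Jensen, gives
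$$\Gamma\le C\alpha(\ell)\,\mathbb EI_x^2+C\,(tN(\ell))^2\alpha(\ell)^2B_1.$$
If $tN(\ell)\le c_0$ for a small enough $c_0\le1$, the last term can be absorbed in (6). We conclude that
$$\mathbb E\big[\mathbb P(\mathrm{Piv}_\ell(x)\mid\mathcal F)^2\big]\le C\,\mathbb EI_x^2/\alpha(\ell)+C(\ell/r)^{2+c}.\tag{7}$$

*Step 3: a variance bound.* Fix $T$. Then $Z=\mathbb E[g\mid\mathcal F]$ is a function of the spins in $\Lambda_{R+1}$, and $\mu(Z\mid\sigma_D)=\mu(g\mid\sigma_D)$. Partition $\Lambda_{R+1}\setminus D$ by a grid of mesh $\ell/8$. Reveal $\sigma_D$, and then the cells one by one.

For a cell $Q$, let $Q'$ be its $\ell/8$-neighborhood. Let $\Delta_Q$ be the oscillation of $Z$ when the spins in $Q'$ vary and the others stay fixed. By (1), changing the revealed values in $Q$ changes the conditional law on $\Lambda_{R+1}\setminus Q'$ by at most $r^Ce^{-c\ell}$ in total variation. The martingale increment of $Z$ at $Q$ is therefore bounded by the conditional expectation of $\Delta_Q$ plus $r^Ce^{-c\ell}$. Summing squares,
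$$V(t)\le2\sum_Q\mathbb E\Delta_Q^2+r^Ce^{-c\ell}.$$

Changing spins in $Q'$ affects the conditional law of $\sigma$ given $\mathcal F$ only within distance $1$ of $Q'$. Hence $\Delta_Q\le\mathbb P(\mathrm{Piv}_\ell(x)\mid\mathcal F)$ for every $x$ within $\ell/4$ of $Q$. At least $c\ell^2$ even sites of $\Lambda_{2R}\setminus D$ qualify, and each site qualifies for boundedly many cells. Average (7) over these sites and use (5). For $t\le c_0/N(\ell)$ this gives
$$V(t)\le\frac{-C\,V'(t)}{\ell^2\alpha(\ell)}+Cr^{2\delta}(\ell/r)^c+r^Ce^{-c\ell}.\tag{8}$$

*Step 4: integration.* Put $n_k=N(2^k)$. Since $\alpha$ is nonincreasing, $n_k\le n_{k+1}\le5n_k$.

By Lemma 4.3 and (2), there are $\varepsilon_1,c_1>0$ with the following property. If $2^{k_1}$ is the largest power of $2$ below $r^{1-\varepsilon_1}$, then $n_{k_1}\ge r^{c_1}/\theta^+(r)$ for large $r$. Put $t_*=\theta^+(r)r^{-c_1/2}$, and let $k_0$ be the first index with $n_{k_0}\ge1/t_*$. Then $n_{k_1}/n_{k_0}\ge r^{c_1/2}/5$, and $2^{k_0}\ge r^c$ because $n_k\le4^{k+1}$.

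For small $\delta$ and $k_0<k\le k_1$, the error terms in (8) with $\ell=2^k$ total at most $r^{-c_2}$, where $c_2>0$ does not depend on $\delta$. Thus
$$-V'(t)\ge c\,(n_k-n_{k-1})\big(V(t)-r^{-c_2}\big)\qquad\text{for }t\le c_0/n_k.$$

Call $k\in(k_0,k_1]$ *good* if $n_k\ge(1+\lambda)n_{k-1}$. If there are $j$ good indices, then $5^j(1+\lambda)^{\log_2r}\ge r^{c_1/2}/5$. For a small fixed $\lambda$, it follows that $j\ge c\log r$.

For good $k$, the intervals $[c_0/((1+\lambda)n_k),\,c_0/n_k]$ lie in $[0,t_*]$ and have disjoint interiors. Across each of them, $(V-r^{-c_2})_+$ decreases by a fixed factor. Hence $V(t_*)\le r^{-c_2}+r^{-c_3}$. As $V$ is nonincreasing, any sufficiently small $\delta$ has the required property. $\square$

**6. Proof of Theorem 1.1.** Write $\theta=\theta^+$, and take $\delta$ from Proposition 5.1. By (2), we can fix $\gamma<1$ so close to $1$ that
$$(\theta(r)r^{-\delta})^\gamma\le\theta(r)r^{-\delta/2}\qquad\text{for large }r.$$
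Let $\zeta>0$ be small compared with $\delta$. Define $r_{n+1}=2\lceil r_n^{1+\zeta}\rceil$, with $r_0$ so large that $r_{n+1}\ge100r_n$ and $9r_{n+2}\le r_n^{1+\delta}$ for all $n$. Constants may now depend on $r_0$.

Let $g_n$ be the product of the following two functions:

- the average of $1_{\chi^+_{a,b}}$ over $a\in[r_n,2r_n]$ and $b\in[8r_{n+1},9r_{n+1}]$;
- the average of $1-1_{\chi^-_{a,b}}$ over $a\in[3r_n,4r_n]$ and $b\in[5r_n,6r_n]$.

Put $G_n=g_0\cdots g_n$. The circuits link consecutive crossings, so $G_n$ vanishes outside $\mathcal A_n:=\chi^+_{2r_0,r_{n+1}}$. Put $p_n=\mu(g_n)$ and $P_n=\prod_{j\le n}(p_j/2)$. By FKG, (RSW) and (2),
$$c^{n+1}\theta(r_{n+1})\le P_n\le\mu(G_n)\le C\theta(r_{n+1}).\tag{9}$$

LEMMA 6.1. *Let $n$ be large and $M\ge2r_n^{1+\delta}$. If $0\le f\le1$ and $\mathcal E_{M,\gamma}(f)\le1$, then*
$$\mu(fG_{n+1})\ge\tfrac12p_{n+1}\,\mu(fG_n)-C\theta(r_{n-1})\,r_n^{-\delta/4}.$$

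PROOF. Use the setting of Section 5 with $r=r_n$, $D=\Lambda_{r_{n+1}/2}$ and $t=\theta(r_n)r_n^{-\delta}$. Let $\Phi$ be $g_n$ or $g_ng_{n+1}$. Put $\bar\Phi=\mu(\Phi\mid\sigma_D)$ and $\Delta=\mathbb E[\Phi\mid\mathcal F]-\bar\Phi$.

The function $\Phi$ is a product of at most four smoothed crossing functions at scale $r_n$. Let $\Sigma$ be their sum. Both $\Phi$ and $\Sigma-\Phi$ are increasing. For fixed $T$, so are their conditional expectations given $\mathcal F$, and these are positively correlated under $\mu(\cdot\mid\sigma_D)$. Hence, by Proposition 5.1,
$$\mathbb E\Delta^2=V_\Phi(t)\le V_\Sigma(t)\le16r_n^{-\delta}.$$

Since $G_{n-1}$ is determined by $\sigma_D$,
$$\mu\big(fG_{n-1}(\Phi-\bar\Phi)\big)=\mathbb E\big[G_{n-1}\Phi\,(f-\mathbb E[f\mid\mathcal F])\big]+\mathbb E\big[G_{n-1}\,\mathbb E[f\mid\mathcal F]\,\Delta\big].$$
By Cauchy–Schwarz, Lemma 3.2 and (9), the first term has absolute value at most
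$$C(\theta(r_n)t^\gamma)^{1/2}\le C\theta(r_n)r_n^{-\delta/4}.$$
The second has absolute value at most $\mathbb E[G_{n-2}|\Delta|]$. Now $G_{n-2}$ depends on the spins in $\Lambda_{9r_{n-1}}$, while $\Delta$ depends only on $T$ and the spins outside $\Lambda_{r_n-2}$. By (1) and (9), this term is at most $C\theta(r_{n-1})r_n^{-\delta/2}$.

Finally, FKG and (1) give
$$\mu(g_ng_{n+1}\mid\sigma_D)\ge\tfrac12p_{n+1}\,\mu(g_n\mid\sigma_D).$$
Multiply by $fG_{n-1}\ge0$ and integrate. Applying the preceding estimates to both choices of $\Phi$ proves the lemma. $\square$

PROOF OF THEOREM 1.1. By (9) and (2), the error in Lemma 6.1 divided by $P_{n+1}$ is at most $C^nr_n^{C_1\zeta-\delta/4}$, where $C_1$ does not depend on $\zeta$. We take $\zeta\le\delta/(8C_1)$. Since $r_n$ grows doubly exponentially, there is $n_0$ such that these ratios sum to at most $1/4$ over $n\ge n_0$.

We claim that
$$\mathbb Ee^{-\tau_{\mathcal A_N}}\ge P_{n_0}/2\qquad\text{for every }N>n_0.\tag{10}$$
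Suppose that this fails for some $N$. For large $M$, the function $v_M$ of Lemma 3.1 for the event $\mathcal A_N$ then satisfies $\mu(v_M)<P_{n_0}/2$. Put $f=1-v_M$. Then $0\le f\le1$ and $\mathcal E_{M,\gamma}(f)\le\mu(v_M)\le1$. Also
$$\mu(fG_{n_0})\ge\mu(G_{n_0})-\mu(v_M)\ge P_{n_0}/2.$$
Applying Lemma 6.1 for $n_0\le n<N$ gives $\mu(fG_N)/P_N\ge1/4$. But $f=0$ on $\mathcal A_N$ and $G_N=0$ off $\mathcal A_N$. This contradiction proves (10).

Let $E_N$ be the closure of $\{t:\sigma(t)\in\mathcal A_N\}$, and let $E=\bigcap_NE_N$. By (10), there is $s_0$ such that $\mathbb P(\tau_{\mathcal A_N}<s_0)\ge c$ for all $N$. By compactness, the closure of $\{S_s:s\le s_0\}$ meets $E$ with positive probability.

If $t\in E$, then $\sigma(t)$ or $\sigma(t-)$ lies in every $\mathcal A_N$. Almost surely, at all times these two configurations differ in at most one site. So $\mathcal C_t^+$ occurs for every $t\in E$. In particular, $0\notin E$ almost surely.

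We now use the standard codimension argument for subordinators (see [8]). The closed range of $S$ meets an interval of length $\varepsilon$, at distance at least $d$ from $0$, with probability at most $C_d\varepsilon^{1-\gamma}$. It therefore almost surely misses any fixed subset of $(0,\infty)$ of dimension less than $1-\gamma$. Since $S$ is independent of $E$, we get $\dim E\ge1-\gamma$ with positive probability.

The set $\mathcal T$ of times at which $\mathcal C_t^+$ occurs is the union of the countably many sets obtained from $E$ by translating the origin. The process is ergodic under spatial translations, being a factor of $\mu$ and an independent i.i.d. graphical construction. Hence $\dim(\mathcal T\cap I)$ is almost surely constant for each interval $I$. By stationarity and countable stability of dimension, the constant is the same for all nonempty open intervals. It is at least $d(\beta):=1-\gamma$. $\square$

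**7. Proof of Theorem 1.2 and Corollary 1.3.** Let $\beta=\beta_c$ and $h=0$, with the notation of Section 2.2. We use two known facts. The first is that $\mu(\mathcal C^+)=0$ [3]. The second is the value of the alternating four-arm exponent,
$$\alpha(n)=n^{-21/8+o(1)};$$
see [18, Theorem 1.2], and also [13]. All we need from it is that $\sum_nn\alpha(n)<\infty$. Equivalently, $M_x:=\sup\{n:A_x(0,n)\text{ occurs}\}$ has a finite second moment.

PROOF OF THEOREM 1.2. Let $\mathcal R$ be the largest norm of a site in the plus cluster of the origin, after $\sigma_0$ has been set to plus. Consider the local function
$$u_N=\min\Big\{1,\ \frac{\log_+(\mathcal R/N)}{\log N}\Big\}.$$
It equals $1$ on $\{\mathcal R\ge N^2\}$, and $\mu(u_N^2)\le\mu(\mathcal R>N)\to0$. Let $\nabla_xu_N$ be the increase of $u_N$ when $\sigma_x$ is changed from minus to plus. It vanishes unless $0<|x|\le N^2$.

Suppose that this change raises $\mathcal R$ from $a$ to $b>a$. Then $|x|\le a+1$. If $b\ge a+2$, two distinct plus clusters are adjacent to $x$. One contains the origin, and the other reaches distance at least $b-a-1$ from $x$. In all cases,
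$$M_x\ge\min(|x|-1,\ b-a-1).$$
So either $M_x\ge|x|-1$, or $b-a\le M_x+1$. In the latter case,
$$\nabla_xu_N\le\frac{2(M_x+1)}{\max(|x|,N)\log N}.$$
Summing over $x$,
$$\sum_x\mu\big((\nabla_xu_N)^2\big)\le\sum_{x\ne0}\mu\big(M_x\ge|x|-1,\ \nabla_xu_N\ne0\big)+\frac{C}{\log N}.$$

For fixed $x$, the summand on the right tends to $0$, since all plus clusters remain finite after two spins are changed. It is bounded by $\alpha(|x|-1)$, which is summable over $\mathbb Z^2$. By dominated convergence, $\sup_M\mathcal E_{M,1}(u_N)\to0$.

Lemma 3.1 with $\gamma=1$ now shows that $\mathbb Ee^{-\tau_{\{\mathcal R\ge N^2\}}}\to0$. Hence, almost surely, the origin lies in an infinite plus cluster at no time. A union bound over sites completes the proof. $\square$

PROOF OF COROLLARY 1.3. The cases $h\ne h_c(\beta)$ are Theorem 1.1 of [2], and the case $h=0$, $\beta>\beta_c$ is Theorem 1.5 of [2]. The remaining cases follow from Theorems 1.1 and 1.2 above, with Fubini's theorem giving the statement about Lebesgue measure.

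For nearest neighbor minus clusters, reverse all spins if $h\ne0$ or $\beta\le\beta_c$, where the Gibbs state is unique. If $h=0$ and $\beta>\beta_c$, use Theorem 1.4 of [2]. $\square$
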